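\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Neg}{\operatorname{neg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Sharp estimates for cosine type potentials]{Sharp localization and density of states estimates for quasi-periodic operators on $\Z^d$ with cosine type potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\varepsilon\Delta+v(\theta+x\cdot\omega)$ on $\Z^d$ with small $\varepsilon$, a Brjuno frequency, and a possibly asymmetric $C^{1,1}$ potential of cosine type. We prove that the density of states measure of every Borel set $A$ is at most $C|A|^{1/2}$. Thus the integrated density of states is absolutely continuous and $\frac12$-H\"older continuous, and this exponent is attained. We also prove exponential dynamical localization in expectation at the optimal rate $|\log\varepsilon|+O(1)$, and Anderson localization outside a set of phases of Hausdorff dimension zero. The results extend to exponentially decaying hopping. The uniform bound on the density of states fails for a potential that lies in $C^{1,\alpha}$ for every $\alpha<1$.
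\end{abstract}
\maketitle

\section{Introduction}
Since the works of Sinai \cite{Sin87} and Fr\"ohlich--Spencer--Wittwer \cite{FSW90}, potentials of cosine type have been the basic test of how much of the theory of the almost Mathieu operator survives without analyticity. For $C^2$ potentials of this type on $\Z^d$, with Diophantine frequency and small hopping, Cao, Shi and Zhang \cite[Theorem 1.1]{CSZ24} proved three statements: Anderson localization for almost every phase, finiteness of the averaged moments of the position operator, and the modulus of continuity $\eta^{1/2}|\log\eta|^{16d}$ for the integrated density of states (IDS). We bring each of the three to a sharp form, under weaker assumptions.

\subsection{Main results}
Write $|x|$ for the $\ell^1$ norm on $\Z^d$, $\|t\|$ for the distance from $t$ to $\Z$, and $|A|$ for Lebesgue measure. We study
\begin{equation}\label{model}
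H(\theta)=V(\theta)+W(\theta),\qquad V(\theta)(x,y)=v(\theta+x\cdot\omega)\delta_{x,y},\qquad \theta\in\T=\R/\Z,
\end{equation}
on $\ell^2(\Z^d)$. The main case is $W=\varepsilon\Delta$, where $\Delta(x,y)=1$ if $|x-y|=1$ and $\Delta(x,y)=0$ otherwise.

We call $v\in C^{1,1}(\T;\R)$ of \emph{cosine type} if $v'$ has exactly two zeros and, for some $c>0$, we have $v''\ge c$ a.e.\ near one of them and $v''\le-c$ a.e.\ near the other. We call $\omega\in\R^d$ a \emph{Brjuno frequency} if
\begin{equation}\label{brjuno}
\sum_{n\ge0}2^{-n}\log\Omega(2^n)<\infty,\qquad \Omega(L):=\max_{0<|k|\le L}\|k\cdot\omega\|^{-1}.
\end{equation}
These classes contain the potentials and frequencies of \cite{CSZ24}. The spectrum $\Sigma$ of $H(\theta)$ does not depend on $\theta$. The IDS is
\[
\cN(E)=\int_\T\langle e_0,1_{(-\infty,E]}(H(\theta))e_0\rangle\,d\theta ,
\]
which agrees with the usual limit of eigenvalue counting functions. Let $\mathcal E$ be the set of $E$ for which there are $c,\kappa>0$ with $\|\cN(E)-m\cdot\omega\|\ge c(1+|m|)^{-\kappa}$ for all $m\in\Z^d$. If $\cN$ is continuous, $\mathcal E$ has full $d\cN$-measure.

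We say that $H(\theta)$ is \emph{localized with rate $\beta$} on a set of energies if its spectrum there is pure point and the corresponding eigenfunctions satisfy $\limsup_{|x|\to\infty}|x|^{-1}\log|\psi(x)|\le-\beta$.

\begin{thm}[Main Theorem]\label{main}
Let $d\ge1$, let $v$ be of cosine type and let $\omega$ be a Brjuno frequency. There are $C\ge1$ and $0<\varepsilon_0<1/C$, depending only on $v$ and $\omega$, such that the following hold for $W=\varepsilon\Delta$ and $0<\varepsilon\le\varepsilon_0$.
\begin{itemize}
\item[1.] For all $\theta$ outside a set of Hausdorff dimension zero, $H(\theta)$ is localized on $\R$ with rate $|\log(C\varepsilon)|$. For every $\theta$ it is localized on $\mathcal E$ with this rate.
\item[2.] For every $x\in\Z^d$,
\[
(\varepsilon/C)^{|x|}\le\int_\T\sup_{t\in\R}|\langle e_x,e^{itH(\theta)}e_0\rangle|\,d\theta\le C|\log\varepsilon|\,(C\varepsilon)^{|x|}.
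\]
\item[3.] For every Borel set $A\subset\R$ and every $0<\eta\le1$,
\begin{equation}\label{ids}
\int_A d\cN\le C|A|^{1/2},\qquad \cN(\min\Sigma+\eta)\ge C^{-1}\eta^{1/2}.
\end{equation}
\end{itemize}
\end{thm}

\begin{rem}
By \eqref{ids}, the IDS is $\frac12$-H\"older continuous and no better. It is absolutely continuous, and its derivative lies in weak $L^2$ but not in $L^2$. Item 2 contains the moment bounds of \cite{CSZ24}. The exceptional set in item 1 is nonempty when $d=1$ and $v$ is even \cite{JS94}.
\end{rem}

We derive Theorem \ref{main} from a statement for long-range, phase-dependent hopping.

\begin{thm}\label{general}
Let $v,\omega$ be as above and let $\sigma>0$. There are $\varepsilon_*,C>0$, depending only on $v,\omega,\sigma$, with the following property. Suppose that $W(\theta)(x,y)=w_{y-x}(\theta+x\cdot\omega)$ is self-adjoint and that, for some $\gamma>\sigma$,
\begin{equation}\label{hop}
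\sum_{k\in\Z^d}e^{\gamma|k|}\|w_k\|_{C^{1,1}}\le\varepsilon_* .
\end{equation}
Then item 1 of Theorem \ref{main} holds with rate $\gamma-\sigma$, item 3 holds, and
\begin{equation}\label{edl}
\int_\T\sup_{t\in\R}|\langle e_x,e^{itH(\theta)}e_0\rangle|\,d\theta\le C(1+\gamma)e^{-(\gamma-\sigma)|x|}.
\end{equation}
\end{thm}

A remark in \cite[\S3.2]{CSZ24} asks whether $C^2$ can be relaxed to piecewise $C^1$ together with a Morse condition. For H\"older bounds uniform in $\varepsilon$, such as \eqref{ids} or the bound of \cite{CSZ24}, the threshold on the H\"older scale is $C^{1,1}$.

\begin{thm}\label{counter}
Suppose $k\cdot\omega\notin\Z$ for $k\ne0$. There is $v\in\bigcap_{\alpha<1}C^{1,\alpha}(\T;\R)$ with exactly two critical points, near which it equals $\cos2\pi\theta$, and there are $E_j\in\R$ and positive $\varepsilon_j,\eta_j\to0$, such that the IDS for $W=\varepsilon_j\Delta$ satisfies
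$\cN(E_j+\eta_j)-\cN(E_j-\eta_j)\ge\eta_j^{1/j}$.
\end{thm}

\begin{rem}
Theorem \ref{counter} does not assert that the IDS fails to be H\"older continuous for one fixed $\varepsilon$. We also make no claim that \eqref{brjuno} is necessary, although item 3 needs some arithmetic condition \cite{ALSZ}.
\end{rem}

\subsection{Previous works}
The evenness assumption of \cite{FSW90} was removed by Forman and VandenBoom \cite{FV21}. On $\Z^d$, almost sure localization for cosine type potentials goes back to Chulaevsky and Dinaburg \cite{CD93,Din97}. The even case was treated by multi-scale analysis in \cite{CSZ23}, with an arithmetic description of the phases, and the general case in \cite{CSZ24}.

Exponential dynamical localization in expectation was proved for the almost Mathieu operator by Jitomirskaya and Kr\"uger \cite{JK13}, and for the exact cosine on $\Z^d$ by Ge, You and Zhou \cite{GYZ23}. The latter proof uses Aubry duality and reducibility, which are not available for a $C^2$ potential.

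The exponent $\frac12$ without loss is known for the exact cosine, again through duality \cite{Amo09,AJ10}, and for analytic Type I operators on $\Z$ \cite{GJ24}. The result closest to \eqref{ids} is due to Xu, Ge and Wang \cite{XGW}. For $d=1$, nearest neighbor hopping, Diophantine frequency and $C^2$ cosine type potentials, they proved $\int_A|L'(E)|\,dE\le C|A|^{1/2}$ for the Lyapunov exponent $L$, using transfer matrices. This is the counterpart of \eqref{ids} under the Thouless formula, so the upper bound in \eqref{ids} should be regarded as new only outside that setting.

For analytic potentials on $\Z^d$ and Diophantine frequencies, localization and H\"older continuity were recently obtained in \cite{CSZ26,LWYZ}, and absolute continuity of the IDS in \cite{WXYZ,LWYZ}. These arguments rely on analyticity. Outside the cosine class the optimal exponent can be smaller than $\frac12$ \cite{YY26}.

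\subsection{New ingredients of the proof}
We fix the energy and follow two zeros of a Schur complement in the phase variable. This idea is due to Bourgain \cite{Bou00}, and \cite{CSZ26} develops it for analytic potentials. We replace analyticity by the strict concavity of a $2\times2$ determinant. Its two diagonal entries are monotone in opposite directions, and they play the part of the interlacing curves of \cite{FV21,CSZ24}. No eigenvalues are parametrized, so level crossings need no separate treatment. Three further points give the sharp estimates.

First, we count negative directions through the whole induction. This identifies $\cN(E)$ with the difference of the two zeros, modulo a short integer combination of the frequencies and a negligible error. The IDS can then select resonant energies, as the rotation number does for cocycles in \cite{Eli92}.

Second, the speed at which the zeros move with $E$ obeys an \emph{additive} recursion. Nothing is lost multiplicatively from one scale to the next.

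Third, a single deterministic inequality bounds $\psi(0)\psi(x)$ for all generalized eigenfunctions. It has only first order poles in $\theta$, so averaging over $\theta$ keeps the decay rate.

\subsection{Organization of the paper}
Section \ref{pre} states the elementary tools, which are proved in the appendices. Section \ref{msa} contains the induction and the counting formula. The three theorems are proved in Section \ref{proofs}.

\section{Preliminaries}\label{pre}
Assume \eqref{hop} with $\varepsilon_*\le1$, so that $\Sigma\subset[-E_*,E_*]$ with $E_*=\|v\|_\infty+1$. All energies below satisfy $|E|\le E_*+1$. Put $T=H(\theta)-E$. For a matrix $X$ indexed by subsets of $\Z^d$, let $X_{PQ}$ be its $P\times Q$ block, and let
\[
\|X\|_\beta=\max\Big(\sup_x\sum_ye^{\beta|x-y|}|X(x,y)|,\ \sup_y\sum_xe^{\beta|x-y|}|X(x,y)|\Big),\qquad\beta\ge0 .
\]
This norm is submultiplicative and dominates the operator norm. If $X$ depends on $(\theta,E)$ in a rectangle (possibly a point), $\|X\|_{\beta,2}$ is its $C^{1,1}$ norm. It is the largest of the suprema of $X,\partial_\theta X,\partial_EX$ and the Lipschitz constants of $\partial_\theta X,\partial_EX$, all measured in $\|\cdot\|_\beta$. Inequalities for $\partial_\theta^2$ are meant for every $E$ and a.e.\ $\theta$.

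Let $P\subset\Z^d$ and $Q=\Z^d\setminus P$. If $T_{QQ}$ is invertible, let $G^P$ be its inverse extended by zero, and put
\[
K^P=(1-G^PT)1_P,\qquad S^P=(T-TG^PT)_{PP}.
\]

\begin{lem}[Schur complements]\label{schur}
Suppose $\|G^P\|_\beta<\infty$, where $0<\beta\le\gamma$.
\begin{enumerate}
\item If $\psi$ is polynomially bounded and $T\psi=0$, then $\psi=K^P(\psi|_P)$ and $S^P(\psi|_P)=0$. Moreover $\partial_ES^P\le-1$.
\item Let $\hat P\subset P$ and $U=P\setminus\hat P$. Then $G^{\hat P}$ exists if and only if $S^P_{UU}$ is invertible. In that case
\[
G^{\hat P}=G^P+K^P(S^P_{UU})^{-1}(K^P)^*,\qquad
S^{\hat P}=S^P_{\hat P\hat P}-S^P_{\hat PU}G^{\hat P}_{UU}S^P_{U\hat P}.
\]
\item If $\|G^P\|_\beta\le\delta^{-7}$ on a rectangle, with $\delta$ small in terms of $v$, then
\[
\|G^P\|_{\beta,2},\ \|K^P\|_{\beta,2},\ \|S^P\|_{\beta,2}\le\delta^{-22},\qquad
\|S^P-(V-E)_{PP}\|_{\beta,2}\le\varepsilon_*\delta^{-22}.
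\]
\end{enumerate}
\end{lem}

\begin{lem}[Convex functions]\label{convex}
Let $F\in C^{1,1}(I)$ satisfy $F''\ge\mu>0$ on a compact interval $I$. Then $|\{|F|\le t\}|\le6\sqrt{t/\mu}$.

Suppose also that $F$ is positive at both ends of $I$ and has a critical point $\theta_c$. Let $\theta_1<\theta_2$ be the zeros of $F$ if $F(\theta_c)<0$, and put $\theta_1=\theta_2=\theta_c$ otherwise. With $D=\theta_2-\theta_1$,
\[
|F(\theta)|\ge\tfrac\mu2|\theta-\theta_1||\theta-\theta_2|,\qquad |F'(\theta_i)|\ge\mu D/2 .
\]
\end{lem}

A bounded measurable family $X(\theta)$ is \emph{covariant} if $X(\theta+p\cdot\omega)(x,y)=X(\theta)(x+p,y+p)$. We allow it to act on $\ell^2(P(\theta))$, where $P(\theta+p\cdot\omega)=P(\theta)-p$, and then extend it by zero. For self-adjoint $X$ let
\[
\nu(X)=\int_\T\langle e_0,1_{(-\infty,0)}(X(\theta))e_0\rangle\,d\theta .
\]
Thus $\nu(H-E)=\cN(E-0)$. Part (2) below is the covariant form of the inertia formula of Haynsworth \cite{Hay68}.

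\begin{lem}[Counting negative directions]\label{inertia}
The following hold for covariant self-adjoint families.
\begin{enumerate}
\item If $X\le Y$, then $\nu(X)\ge\nu(Y)$. In particular, $\nu(X+R)=\nu(X)$ whenever $\sup_\theta\|R\|\,\sup_\theta\|X^{-1}\|<1$.
\item If $X=(X_{ij})_{i,j=1,2}$ for a covariant partition of the sites, and $X_{11}^{-1}$ is uniformly bounded, then $\nu(X)=\nu(X_{11})+\nu(X_{22}-X_{21}X_{11}^{-1}X_{12})$.
\end{enumerate}
\end{lem}

We also use Schnol's theorem (see \cite{Han19} for long-range operators). It says that the spectral measures of $H(\theta)$ are carried by the energies $E$ at which $H(\theta)\psi=E\psi$ has a nonzero polynomially bounded solution.

\section{Multi-scale analysis}\label{msa}
Let $L_0=0$ and $L_n=2^{11n}$ for $n\ge1$. Take $\delta_0\le(100\,\Omega(2L_1))^{-1}$ small in terms of $v$, and put $\delta_{n+1}=\delta_n^{1000}/\Omega(2L_{n+2})$. Then
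\begin{equation}\label{dio}
\|k\cdot\omega\|\ge100\delta_n\qquad(0<|k|\le2L_{n+1}).
\end{equation}
We have $|\log\delta_n|=1000^n|\log\delta_0|+\sum_{j=1}^n1000^{n-j}\log\Omega(2L_{j+1})$. Since $1000<2^{11}$, condition \eqref{brjuno} gives
\begin{equation}\label{summ}
\sum_{n\ge1}|\log\delta_{n+1}|/L_n<\infty .
\end{equation}
Let $s=\sigma/5$. Put $s_n=0$ for $n<n_0$ and $s_n=200|\log\delta_{n+1}|/L_n$ for $n\ge n_0$, where $n_0\ge1$ is so large that $\sum s_n\le s$. Finally put $\varepsilon_*=\delta_{n_0}^{200}$, $\gamma_0=\gamma$ and $\gamma_{n+1}=\gamma_n-s_n$. For every $n\ge0$,
\begin{equation}\label{tiny}
\varepsilon_*e^{-s_nL_n}\le\delta_{n+1}^{200},\qquad\gamma_n\ge\gamma-s>s .
\end{equation}

\begin{lem}\label{local}
Let $\Gamma\subset\hat P\subset P$ with $\dist(\Gamma,P\setminus\hat P)>L_n$, and let $s\le\beta\le\gamma$. If $\|G^P\|_\beta,\|G^{\hat P}\|_\beta\le\delta_{n+1}^{-7}$ on a rectangle, then
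$\|S^P_{\Gamma\Gamma}-S^{\hat P}_{\Gamma\Gamma}\|_{\beta-s_n,2}\le\delta_{n+1}^{100}$.
\end{lem}
\begin{proof}
With $U=P\setminus\hat P$, the difference is $S^P_{\Gamma U}G^{\hat P}_{UU}S^P_{U\Gamma}$. By Lemma \ref{schur}(3), the first factor has norm at most $\varepsilon_*e^{-s_nL_n}\delta_{n+1}^{-22}$, and the others have norm at most $\delta_{n+1}^{-22}$. Now use \eqref{tiny}.
\end{proof}

\subsection{Induction definitions and hypotheses}
Fix $E_0\in[-E_*,E_*]$ and let $J_n=[E_0-\delta_n^8,E_0+\delta_n^8]$. A \emph{resonance} is a pair $(z,\Gamma)$ with center $z\in\T$ and shape $\Gamma\subset\Z^d$. An \emph{$n$-frame} is a list of resonances with a radius $r_n$, of one of two types.
\begin{itemize}
\item[] \textbf{Type I.} There are two resonances $(z_\pm,\{0\})$, the radius is $r_n=\delta_n^5$, and $\|z_+-z_-+k\cdot\omega\|>\delta_n$ for all $|k|\le L_n$.
\item[] \textbf{Type II.} There is one resonance $(z,\Gamma)$, the radius is $r_n=10\delta_n$, and $\Gamma=\{0\}$ or $\Gamma=\{0,k\}$ with $0<|k|\le L_n$.
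\end{itemize}
An \emph{$r$-cluster at $\theta$} is a set $p+\Gamma$, where $(z,\Gamma)$ belongs to the frame and $\|\theta+p\cdot\omega-z\|\le r$. Its \emph{phase} is $\theta+p\cdot\omega$. By \eqref{dio} and the separation required in Type I,
\begin{equation}\label{sep}
\text{distinct $3r_n$-clusters at $\theta$ are more than $L_n$ apart.}
\end{equation}
Let $P_n(\theta,r)$ be the union of the $r$-clusters, and let $P_n(\theta)=P_n(\theta,r_n)$. A set is \emph{$n$-admissible at $\theta$} if it is a union of $3r_n$-clusters and contains $P_n(\theta)$. For each resonance put $I_z=[z-r_n,z+r_n]$ and $P^z=P_n(z,2r_n)$. By the triangle inequality,
\begin{equation}\label{frozen}
\theta+p\cdot\omega\in I_z\quad\Longrightarrow\quad p+P^z\text{ is $n$-admissible at }\theta .
\end{equation}

\begin{hp}\label{h1}
If $\theta\in\T$, $E\in J_n$ and $P$ is $n$-admissible at $\theta$, then $\|G^P(\theta,E)\|_{\gamma_n}\le\delta_n^{-7}$.
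\end{hp}

Granting this, we attach to each resonance the functions
\[
M(\theta,E)=S^{P^z}(\theta,E)_{\Gamma\Gamma},\qquad F=\det M,\qquad(\theta,E)\in I_z\times J_n .
\]
The set $P^z$ does not vary with $\theta$, so $\|M\|_{\gamma_n,2}\le\delta_n^{-22}$. In Type I we write $a_\pm$ for the scalar function $M$ attached to $z_\pm$. If $\Gamma=\{0,k\}$, we write
$M=\left(\begin{smallmatrix}a_+&b\\ \bar b&a_-\end{smallmatrix}\right)$, with $a_+$ at the site $0$. We denote by $\Neg M$ the number of negative eigenvalues of $M$.

\begin{hp}\label{h2}
{\rm(a)} Whenever $a_\pm$ are defined, $\pm\partial_\theta a_\pm\ge\delta_n^2$.

{\rm(b)} In Type I, $a_\pm(\cdot,E_0)$ has a zero $\zeta_\pm$ with $|\zeta_\pm-z_\pm|\le r_n/2$.

{\rm(c)} In Type II there is a sign $\iota$, equal to $-1$ if $\#\Gamma=2$, such that
\[
\iota\,\partial_\theta^2F\ge\delta_n^2,\qquad \iota F(z\pm\tfrac{r_n}2,E_0)>0,\qquad\pm\iota\,\partial_\theta F(z\pm\tfrac{r_n}2,E_0)>0 .
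\]
\end{hp}

In Type II we let $\theta_c,\theta_1,\theta_2,D$ be given by Lemma \ref{convex} for $\iota F(\cdot,E_0)$. The three points lie within $r_n/2$ of $z$.

\begin{prop}\label{induction}
For every $E_0$, the construction below produces frames satisfying Hypotheses \ref{h1} and \ref{h2} at all scales $n\ge0$.
\end{prop}

\subsection{The initial scale}
The size of $v'$ is comparable to the distance from the critical points. Suppose that $v=E_0$ has two solutions more than $\delta_0$ apart. Each is then at least $c\delta_0$ from the critical points. We take them as the centers $z_\pm$ of a Type I frame, labelled so that $\pm v'\ge c\delta_0$ on $I_{z_\pm}$. Otherwise we take the Type II frame $(z,\{0\})$, where $z$ is the critical point whose value is nearest to $E_0$. All solutions of $v=E_0$ are then within $\delta_0$ of $z$.

In both cases $|v-E|\ge c\delta_0^6$ outside the intervals $I_z$, for $E\in J_0$. A Neumann series gives Hypothesis \ref{h1}. By Lemma \ref{schur}(3),
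\begin{equation}\label{M0}
\|M-(v-E)\|_{0,2}\le\delta_0^{99},
\end{equation}
and Hypothesis \ref{h2} follows.

\subsection{Construction of the next scale}
Let an $n$-frame satisfy both hypotheses. We abbreviate
\[
\delta=\delta_{n+1},\qquad B=\delta_n^{-22}\le\delta^{-0.022},\qquad\mu=\delta_n^2\ge\delta^{0.002}.
\]
Let $\cM(\theta,E)$ be the operator on $\ell^2(P_n(\theta))$ that is the direct sum of the blocks $M(\theta+p\cdot\omega,E)$ over the $r_n$-clusters $p+\Gamma$. We claim that
\begin{equation}\label{block}
\|S^{P_n(\theta)}-\cM\|_{\gamma_{n+1}}\le\delta^{99}\qquad(\theta\in\T,\ E\in J_n).
\end{equation}
The entries between different clusters contribute at most $\varepsilon_*Be^{-s_nL_n}$, by \eqref{sep}. For a diagonal block, apply Lemma \ref{local} to $P_n(\theta)\subset p+P^z$ with $\beta=\gamma_n$, using \eqref{frozen}. This proves \eqref{block}.

We now define the new frame. To each new resonance we also attach a model $\tilde M$ for its matrix.

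\subsubsection{Frames of Type I}\leavevmode

\emph{Case 1: $\|\zeta_+-\zeta_-+k\cdot\omega\|>\delta$ for all $|k|\le L_{n+1}$.} The new frame is of Type I with centers $\zeta_\pm$, and $\tilde M_\pm=a_\pm$.

\emph{Case 2: $\|\zeta_+-\zeta_-+k\cdot\omega\|\le\delta$ for some $|k|\le L_{n+1}$.} Then $|k|>L_n$, because $\delta+r_n<\delta_n$. The new frame is $(\zeta_+,\{0,k\})$, of Type II, and
\[
\tilde M(\theta,E)=\operatorname{diag}\big(a_+(\theta,E),\,a_-(\theta+k\cdot\omega,E)\big).
\]
On the new rectangle both entries have modulus at most $12B\delta$. Hence
\begin{equation}\label{concave}
\partial_\theta^2\det\tilde M\le-2\mu^2+24B^2\delta\le-\mu^2 .
\end{equation}

\subsubsection{Frames of Type II}\leavevmode

\emph{Case 3: $D\le\delta$.} The new frame is $(\theta_c,\Gamma)$, of Type II, and $\tilde M=M$.

\emph{Case 4: $D>\delta$.} The function $\Neg M(\cdot,E_0)$ has the same value at both ends of $I_z$, and it changes by one at each of $\theta_1,\theta_2$. Call $\theta_+$ the zero at which it drops and $\theta_-$ the zero at which it rises. If $\Gamma=\{0\}$, put $x_\pm=0$ and $g_\pm=1$. Otherwise let $g_\pm$ be a diagonal entry of $M$ whose modulus is largest at $(\theta_\pm,E_0)$, and let $x_\pm\in\Gamma$ be the \emph{other} site. The new frame is of Type I with centers $\theta_\pm+x_\pm\cdot\omega$, and
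\[
\tilde M_\pm(\theta+x_\pm\cdot\omega,E)=F(\theta,E)/g_\pm(\theta,E).
\]
The required separation of the centers follows from $\delta<D\le10\delta_n$ and \eqref{dio}.

At $(\theta_\pm,E_0)$ we have $|\partial_\theta F|\ge\mu\delta/2$. If $\#\Gamma=2$, then $|b|^2=a_+a_-\le g_\pm^2$ there, and so $|\partial_\theta F|\le4B|g_\pm|$. For $|\theta-\theta_\pm|\le3\delta^5$ and $E\in J_{n+1}$, the functions $g_\pm$, $F$ and $\nabla F$ vary by $O(B^2\delta^5)$, where $\nabla=(\partial_\theta,\partial_E)$. On this rectangle we therefore have
\begin{equation}\label{pivot}
\delta^{1.1}\le|g_\pm|\le B,\qquad
\big|g_\pm\nabla(F/g_\pm)-\nabla F(\theta_\pm,E_0)\big|\le\delta^{3.5}.
\end{equation}
In particular,
\begin{equation}\label{slope}
\pm\partial_\theta\tilde M_\pm\ge\mu\delta/(4B)\ge\delta^{1.1}.
\end{equation}
The sign is read off from $\Neg M=\Neg g_\pm+\Neg(F/g_\pm)$.

\subsubsection{Green's function estimates}
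Let $\hat P$ be $(n+1)$-admissible at $\theta$, let $E\in J_{n+1}$, and put $P=P_n(\theta)$. Since $31\delta\le r_n/2$, we have $\hat P\subset P$. More precisely, a new cluster is an old cluster in Cases 1 and 3, and a union of two old clusters in Case 2. In Case 4 it is the site $p+x_\pm$ of an old cluster $p+\Gamma$ whose phase is within $3\delta^5$ of $\theta_\pm$. As $D>\delta$, an old cluster contains at most one such site.

Put $U=P\setminus\hat P$. We claim that
\begin{equation}\label{invert}
\|(\cM_{UU})^{-1}\|_{\gamma_{n+1}}\le\delta^{-6.1}.
\end{equation}
Consider an old cluster contained in $U$, with phase $\vartheta$. In Cases 1 and 2, $|\vartheta-\zeta_\pm|>\delta^5$ for the relevant sign. In Case 3, $\vartheta$ is more than $9\delta$ from $\theta_1$ and $\theta_2$. In Case 4 it is more than $\delta^5$ from both, and more than $\delta/2$ from one of them. By Hypothesis \ref{h2} and Lemma \ref{convex}, $|F(\vartheta,E_0)|\ge\mu\delta^6/4$ in all cases, and so $|F(\vartheta,E)|\ge\mu\delta^6/5$. The adjugate of $M$ has weighted norm at most $B$, so the inverse of this block has norm at most $5B/(\mu\delta^6)$. The only other blocks of $\cM_{UU}$ are the entries $g_\pm$ of Case 4, which are covered by \eqref{pivot}. This proves \eqref{invert}.

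By \eqref{block} and \eqref{invert}, $\|(S^P_{UU})^{-1}\|_{\gamma_{n+1}}\le2\delta^{-6.1}$. Lemma \ref{schur} now gives
\[
\|G^{\hat P}\|_{\gamma_{n+1}}\le B+2B^2\delta^{-6.1}\le\delta^{-7},
\]
which is Hypothesis \ref{h1} at scale $n+1$.

\subsubsection{Completion of the induction}
Let $(\hat z,\hat\Gamma)$ be a new resonance, with matrix $\hat M$. We show that
\begin{equation}\label{close}
\|\hat M-\tilde M\|_{0,2}\le\delta^{99}\qquad\text{on }I_{\hat z}\times J_{n+1}.
\end{equation}
Let $\hat P=P_{n+1}(\hat z,2r_{n+1})$. Let $p+\Gamma$ be an old $r_n$-cluster at $\hat z$ that meets $\hat\Gamma$, let $z$ be the center of its resonance, and put $P=p+P^z$. Then $I_{\hat z}+p\cdot\omega\subset I_z$. By \eqref{frozen}, $P$ is $n$-admissible at every point of $I_{\hat z}$, and $\hat P\subset P_n(\hat z)\subset P$. The block of $S^P$ on $p+\Gamma$ is $M(\theta+p\cdot\omega,E)$.

If $p+\Gamma\subset\hat P$, Lemma \ref{local} with $\beta=\gamma_{n+1}$ shows that this block changes by at most $\delta^{100}$ when $P$ is replaced by $\hat P$. Otherwise we are in Case 4 with $\#\Gamma=2$. Let $y$ be the site of $p+\Gamma$ that carries $g_\pm$. By Lemma \ref{schur}(2) and \eqref{pivot},
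\[
\|G^{P\setminus\{y\}}\|_{\gamma_{n+1}}\le B+B^2\delta^{-1.1},\qquad S^{P\setminus\{y\}}(0,0)=\tilde M_\pm ,
\]
and we apply Lemma \ref{local} to $\hat P\subset P\setminus\{y\}$. There remains the off-diagonal entry in Case 2. Since $|k|>L_n$, its $C^{1,1}$ norm is at most $\varepsilon_*\delta^{-22}e^{-\gamma_{n+1}L_n}\le\delta^{100}$. This proves \eqref{close}.

The diagonal entries of $\tilde M$ have slopes of the right sign and of size at least $\delta^{1.1}$. In Cases 1 and 4 they vanish at $(\hat z,E_0)$. So \eqref{close} gives parts (a) and (b) of Hypothesis \ref{h2}. In Cases 2 and 3, the function $\tilde F=\det\tilde M$ satisfies $\iota\,\partial_\theta^2\tilde F\ge\mu^2$, by \eqref{concave} or by induction. At $E_0$ its critical point and its zeros lie within $\delta$ of $\hat z$. At $\hat z\pm5\delta$ we thus have $\iota\tilde F\ge8\mu^2\delta^2$ and $\pm\iota\,\partial_\theta\tilde F\ge4\mu^2\delta$. Since $\|\det\hat M-\tilde F\|_{0,2}\le CB\delta^{99}$, part (c) follows. This proves Proposition \ref{induction}. \qed

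\subsection{Counting the states}
Let $\nu_n=\nu(T(\cdot,E_0)_{QQ})$ with $Q=\Z^d\setminus P_n(\theta)$. For $E\in J_n$ define
\[
\cN_n(E)=\nu_n+\nu(\cM(\cdot,E))=\nu_n+\sum_{(z,\Gamma)}\int_{I_z}\Neg M(\vartheta,E)\,d\vartheta .
\]
In Type I put $\ell_n=\zeta_+-\zeta_-$. In Type II put
\[
\ell_n=\int_{I_z}\big(\Neg M(\vartheta,E_0)-\Neg M(z+r_n,E_0)\big)\,d\vartheta,\qquad\text{so that }|\ell_n|=D .
\]

\begin{prop}\label{count}
{\rm(1)} The IDS is continuous, and $|\cN-\cN_n|\le\delta_{n+1}^{40}$ on $J_n$.

{\rm(2)} We have $\cN_n(E_0)=\ell_n+m_n\cdot\omega\pmod 1$, with $m_n\in\Z^d$ and $|m_n|\le2L_n$. In Cases 1 and 3, $m_{n+1}=m_n$.
\end{prop}
\begin{proof}
(1) By Hypothesis \ref{h1} and Lemma \ref{inertia}, $\nu(T_{QQ})=\nu_n$ for all $E\in J_n$, and $\cN(E-0)=\nu_n+\nu(S^{P_n(\theta)})$. By \eqref{block}, both $\nu(S^{P_n(\theta)})$ and $\nu(\cM)$ lie between $\nu(\cM+\delta^{99})$ and $\nu(\cM-\delta^{99})$. These two numbers differ by at most twice the measure of the phases with $|F|\le B\delta^{99}$. By Hypothesis \ref{h2} and Lemma \ref{convex}, the difference is at most $\delta^{40}$.

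The function $\cN_n$ is continuous, because $F(\cdot,E)$ has finitely many zeros. So the jump of $\cN$ at $E_0$ is at most $2\delta_{n+1}^{40}$ for every $n$, and it vanishes. As $E_0$ is arbitrary, (1) follows.

(2) Let $\tilde\cN,\tilde\ell$ be obtained from $\cN_{n+1}(E_0),\ell_{n+1}$ by replacing $\hat M$ with $\tilde M$. First,
\[
\cN_{n+1}(E_0)-\ell_{n+1}=\tilde\cN-\tilde\ell\pmod1 .
\]
Indeed, in Type I both sides equal $\nu_{n+1}+\hat z_--\hat z_++2r_{n+1}$. In Type II both equal $\nu_{n+1}+2r_{n+1}\Neg\tilde M(\hat z+r_{n+1},E_0)$.

Second, $\tilde\cN=\cN_n(E_0)$. To see this, take $U=P_n(\theta)\setminus P_{n+1}(\theta)$. Lemma \ref{inertia}, \eqref{block} and \eqref{invert} give $\nu_{n+1}=\nu_n+\nu(\cM_{UU})$. In all four cases the Schur complement of $\cM$ onto $P_{n+1}(\theta)$ is exactly the direct sum of the models $\tilde M$. A second use of Lemma \ref{inertia}(2) gives the claim.

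Third, $\tilde\ell=\ell_n$ in Cases 1 and 3. In Case 2, $\Neg\tilde M=1_{\vartheta<\zeta_+}+1_{\vartheta>\zeta_--k\cdot\omega}$, so $\tilde\ell=\ell_n+k\cdot\omega$. In Case 4, $\ell_n=\theta_+-\theta_-$, so $\tilde\ell=\ell_n+(x_+-x_-)\cdot\omega$. Hence (2) passes from $n$ to $n+1$, with $|m_{n+1}-m_n|\le L_{n+1}$.

At scale $0$ the same argument applies with the model $v-E$. It gives $\tilde\cN=|\{v<E_0\}|=\tilde\ell\pmod 1$, so $m_0=0$.
\end{proof}

In particular, if the $n$-frame is of Type II, then
\begin{equation}\label{label}
\big|\,\|\cN(E_0)-m_n\cdot\omega\|-D\,\big|\le\delta_{n+1}^{40},\qquad D\le10\delta_n .
\end{equation}

\section{Proof of the main results}\label{proofs}
Sections \ref{AL}--\ref{IDS} prove Theorem \ref{general}. Constants may now depend on $v,\omega,\sigma$, and hence on $\delta_0$.

\subsection{Anderson localization}\label{AL}
For $x\ne0$, let $n(x)$ be the least $n$ with $L_n\ge2|x|$. Then $L_{n(x)}\le2^{12}|x|$, and \eqref{summ} gives
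\begin{equation}\label{subexp}
|\log\delta_{n(x)}|=o(|x|).
\end{equation}

\begin{lem}\label{twopoint}
There are finite nonempty sets $Z_n\subset\T$, with $\#Z_n\le C\delta_n^{-9}$, such that the following holds. If $\psi$ is polynomially bounded, $H(\theta)\psi=E\psi$, $|E|\le E_*$, $x\ne0$ and $n=n(x)$, then
\[
\dist(\theta,Z_n)\,|\psi(0)\psi(x)|\le\delta_n^{-69}e^{-(\gamma-3s)|x|}\Big(\sum_ue^{-s|u|}|\psi(u)|\Big)^2 .
\]
If the $n$-frame at $E_0=E$ is of Type I, the factor $\dist(\theta,Z_n)$ can be omitted.
\end{lem}
\begin{proof}
Choose a $\delta_n^8$-net of $[-E_*,E_*]$ with at most $C\delta_n^{-8}$ points. Suppose that the $n$-frame at a point $E_0$ of the net has a shape $\{0,k\}$, and put
\[
h(\vartheta)=\min_{E'\in J_n}\max_\pm|a_\pm(\vartheta,E')|,\qquad\vartheta\in I_z .
\]
Let $\vartheta_1<\vartheta_2$ and $E_1,E_2\in J_n$. Both $a_+$ and $a_-$ decrease in the energy. If $E_2\le E_1$, then $a_+(\vartheta_2,E_2)-a_+(\vartheta_1,E_1)\ge\mu(\vartheta_2-\vartheta_1)$. If $E_2\ge E_1$, the same holds for $-a_-$. Hence $h(\vartheta_1)+h(\vartheta_2)\ge\mu(\vartheta_2-\vartheta_1)$. If $\vartheta_*$ minimizes $h$, we obtain
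\begin{equation}\label{detune}
h(\vartheta)\ge\tfrac\mu2|\vartheta-\vartheta_*| .
\end{equation}
Let $Z_n$ consist of $0$ and of all points $\vartheta_*-p\cdot\omega$ with $|p|\le L_n$, as $E_0$ runs over these points of the net.

Now take $E_0$ in the net with $E\in J_n$, and let $\beta=\gamma-s$. By Lemma \ref{schur},
\begin{equation}\label{poisson}
|\psi(0)\psi(x)|\le B^2\sum_{p,q\in P_n(\theta)}e^{-\beta(|p|+|q-x|)}|\psi(p)\psi(q)| .
\end{equation}
We will use the elementary implication
\begin{equation}\label{elem}
\xi\ge\max(|x|,\,|u|+|u'|-|x|)\quad\Longrightarrow\quad e^{-\beta\xi}\le e^{-(\gamma-3s)|x|}e^{-s|u|-s|u'|}.
\end{equation}
With $(u,u')=(p,q)$, it bounds all terms of \eqref{poisson} for which $|p|+|q-x|\ge|x|$.

In any other term, $|p|<|x|$, $|q|<2|x|$ and $0<|p-q|<2|x|\le L_n$. By \eqref{sep}, $\{p,q\}$ is a cluster $p_0+\{0,k\}$, and there are at most two such terms. Since $|p_0|\le L_n$, \eqref{detune} shows that one diagonal entry of $M(\theta+p_0\cdot\omega,E)$ has modulus at least $\frac\mu2\dist(\theta,Z_n)$.

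Suppose it is the entry at $p$. Take the row $p$ of the equation $S^P(\psi|_P)=0$ for $P=p_0+P^z$. Every other site of $P$ is at least $|p-q|$ away from $p$, so
\[
\tfrac\mu2\dist(\theta,Z_n)|\psi(p)|\le B\sum_{|u-p|\ge|p-q|}e^{-\beta|u-p|}|\psi(u)| .
\]
Insert this in \eqref{poisson} and apply \eqref{elem} with $u'=q$ and $\xi=|p|+|u-p|+|q-x|$. If the large entry is at $q$, use the row $q$ instead, with $u'=p$ and $\xi=|p|+|u-q|+|q-x|$. The total constant is at most $B^2(1+4B/\mu)\le\delta_n^{-69}$.

For the last assertion take $E_0=E$. All clusters are then single sites, so the exceptional terms do not occur.
\end{proof}

Define
\[
\Theta=\Z^d\cdot\omega+\bigcup_{j\ge1}\limsup_{n\to\infty}\{\theta:\ \dist(\theta,Z_n)\le e^{-L_n/j}\}.
\]
By \eqref{summ}, $\sum_n\#Z_n\,e^{-\alpha L_n/j}<\infty$ for all $\alpha>0$ and $j\ge1$. So $\Theta$ has Hausdorff dimension zero. Let $\theta\notin\Theta$, and let $\psi\ne0$ be a polynomially bounded solution with $E\in\Sigma$. As $\Theta$ is invariant, we may translate and assume $\psi(0)\neq0$. Lemma \ref{twopoint} and \eqref{subexp} show that $\psi$ decays with rate $\gamma-3s$. By Schnol's theorem, $H(\theta)$ is localized with this rate.

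Now let $\theta$ be arbitrary and let $E_0=E\in\mathcal E\cap\Sigma$. The numbers $\delta_n$ decay faster than any power of $L_n$, so \eqref{label} shows that the frames are of Type I for all large $n$. The last assertion of Lemma \ref{twopoint} gives the same decay. Thus $H(\theta)$ is localized on $\mathcal E$.

\subsection{Dynamical localization}
Let $\theta\notin\Theta$, and let $\{\psi_i\}$ be an orthonormal eigenbasis of $H(\theta)$. For all $u,u'$ we have $\sum_i|\psi_i(u)\psi_i(u')|\le1$. Summing Lemma \ref{twopoint} over $i$ gives, for $x\ne0$ and $n=n(x)$,
\[
\sup_t|\langle e_x,e^{itH(\theta)}e_0\rangle|\le\sum_i|\psi_i(0)\psi_i(x)|\le\min\Big(1,\frac{\lambda}{\dist(\theta,Z_n)}\Big),
\]
where $\lambda=C\delta_n^{-69}e^{-(\gamma-3s)|x|}\ge e^{-\gamma|x|}$. The integral of the right side is at most $2\,\#Z_n\,\lambda(1+\gamma|x|)$. Together with \eqref{subexp}, this proves \eqref{edl}.

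\subsection{Sharp regularity of the IDS}\label{IDS}
Let $O_j=\{m\cdot\omega:\ |m|\le2L_j\}\subset\T$, and define
\[
\cW(t)=\sum_{j\ge0}\frac{\delta_j}{\dist(t,O_j)}\ \ge\ 2\delta_0 .
\]
If $\cW(t)>\lambda$, then for some $j$ the $j$-th term exceeds $2^{-j-1}\lambda$. Therefore
\begin{equation}\label{weak}
|\{t\in\T:\ \cW(t)>\lambda\}|\le\lambda^{-1}\sum_j2^{j+2}\delta_j\,\#O_j\le C/\lambda .
\end{equation}

Fix $E_0$. At each scale where $a_\pm$ are defined, let
\[
\rho_n=\max_\pm\ \sup|\partial_Ea_\pm/\partial_\theta a_\pm|,
\]
the suprema being taken over the rectangles $I_z\times J_n$. The only scales left out are those of Type II with $\Gamma=\{0\}$, and they form an initial run.

\begin{lem}\label{speed}
Whenever $\rho_n$ is defined, $\rho_n\le C\,\cW(\cN(E_0))$.
\end{lem}
\begin{proof}
Put $t=\cN(E_0)$. If the $0$-frame is of Type I, then $\rho_0\le\delta_0^{-24}$. In Cases 1--3 the diagonal entries of $\tilde M$ are restrictions of the old ones, up to translation. So \eqref{close} gives $\rho_{n+1}\le\rho_n+\delta_{n+1}$. In Case 4, \eqref{pivot}, \eqref{slope} and \eqref{close} give
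\begin{equation}\label{rho4}
\rho_{n+1}\le\max_\pm|\partial_EF/\partial_\theta F|(\theta_\pm,E_0)+\delta_{n+1}.
\end{equation}
In that case let $j\le n$ be the first scale of the current run of Type II frames. The steps from $j$ to $n$ all fall under Case 3, so $m_n=m_j$. Since $D>\delta_{n+1}$, \eqref{label} gives
\begin{equation}\label{Dlow}
\dist(t,O_j)\le2D .
\end{equation}

If $\Gamma=\{0\}$, then $j=0$. By \eqref{M0} and \eqref{close}, $\|F-(v-E)\|_{0,2}\le2\delta_0^{99}$. Lemma \ref{convex}, \eqref{rho4} and \eqref{Dlow} give $\rho_{n+1}\le C/\|t\|$.

If $\#\Gamma=2$, then the $j$-frame arose from Case 2. Summing \eqref{close} over the run, we find that the scale $n$ matrix still obeys bounds of scale $j$:
\[
\|M\|_{0,2}\le2\delta_j^{-22},\qquad\|b\|_{0,2}\le2\delta_j^{99},\qquad
\pm\partial_\theta a_\pm\ge\tfrac12\delta_j^2,\qquad-\partial_\theta^2F\ge\tfrac12\delta_j^2 .
\]
In particular $\rho_n\le4\delta_j^{-24}$. At either zero of $F(\cdot,E_0)$, put $X=a_-\partial_\theta a_+$ and $Y=-a_+\partial_\theta a_-$. Then
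\[
\partial_\theta F=X-Y-\partial_\theta|b|^2,\qquad
|\partial_EF|\le\rho_n(|X|+|Y|)+\big|\partial_E|b|^2\big| .
\]
Since $a_+a_-=|b|^2$ at this point, $XY=|b|^2|\partial_\theta a_+\,\partial_\theta a_-|\ge0$. Hence
\[
|X|+|Y|\le|X-Y|+2\sqrt{XY}\le|\partial_\theta F|+C\delta_j^{77}.
\]
It follows that $|\partial_EF|\le\rho_n|\partial_\theta F|+C\delta_j^{53}$. By Lemma \ref{convex}, $|\partial_\theta F|\ge\delta_j^2D/4$. With \eqref{rho4} and \eqref{Dlow} we obtain
\[
\rho_{n+1}\le\rho_n+\delta_{n+1}+\frac{C\delta_j}{\dist(t,O_j)} .
\]
Each $j$ starts at most one run. Adding these inequalities proves the lemma.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{ids}]
For $0<t<1$ let $e(t)=\min\{E:\cN(E)\ge t\}$. The function $e$ is increasing, $\cN(e(t))=t$, and $d\cN$ is the image of Lebesgue measure under $e$. Take $t$ such that $e'(t)$ exists and $\cW(t)<\infty$, as is true almost everywhere. Put $E_0=e(t)$.

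Infinitely many frames at $E_0$ are of Type I. Otherwise $m_n$ would eventually be constant, and \eqref{label} would put $t$ in some $O_j$. At a Type I scale, the zeros of $a_\pm(\cdot,E)$ move with speed at most $\rho_n$. With $\eta=\delta_n^8$, Proposition \ref{count}(1) and Lemma \ref{speed} give
\[
\cN(E_0+\eta)-t\le2\rho_n\eta+2\delta_{n+1}^{40}<C\,\cW(t)\eta .
\]
Thus $e(t+C\cW(t)\eta)\ge e(t)+\eta$ along a sequence $\eta\to0$. We conclude that
\[
e'(t)\ge\frac1{C\,\cW(t)}\qquad\text{for a.e. }t .
\]

Let $A$ be open, and put $m=\int_Ad\cN=|e^{-1}(A)|$. The integral of $e'$ over the preimage of a component of $A$ is at most the length of that component. By \eqref{weak}, for every $\lambda>0$,
\[
|A|\ge\int_{e^{-1}(A)}e'(t)\,dt\ge\frac1{C\lambda}\Big(m-\frac C\lambda\Big).
\]
If $m>0$, the choice $\lambda=2C/m$ gives $m\le2C|A|^{1/2}$. Outer regularity extends this to all Borel sets.
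\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{ids}]
Let $E_0=\min\Sigma$. Then $\cN(E_0)=0$ and $|E_0-\min v|\le\varepsilon_*$. So the $0$-frame is of Type II and is centered at the minimum of $v$. By \eqref{label} and induction, at every scale $m_n=0$, $D\le\delta_{n+1}^{40}$, and Case 3 occurs. Hence $\|F-(v-E)\|_{0,2}\le2\delta_0^{99}$ at every scale.

Moreover $F(\theta_c,E_0)\le\delta_{n+1}^{99}$. Otherwise \eqref{block} would make $S^{P_n(\theta)}$ invertible, and with it $H(\theta)-E_0$. For $\delta_{n+1}^8\le\eta\le\delta_n^8$ we thus have
\[
F(\vartheta,E_0+\eta)\le\delta_{n+1}^{99}-\eta+C(\vartheta-\theta_c)^2 .
\]
Proposition \ref{count}(1) gives $\cN(E_0+\eta)\ge c\sqrt\eta-D-2\delta_{n+1}^{40}\ge\frac c2\sqrt\eta$, with $c=c(v)$. The range $\delta_0^8\le\eta\le1$ follows by monotonicity. This completes the proof of Theorem \ref{general}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
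Apply Theorem \ref{general} with $\sigma=1$ and $\gamma=\log(\varepsilon_*/(2d\varepsilon))$. Only the lower bound in item 2 remains. The function $\phi(t)=\langle e_x,e^{itH(\theta)}e_0\rangle$ is bounded on $\R$ and has exponential type at most $E_*$. By Bernstein's inequality,
\[
E_*^{|x|}\sup_t|\phi(t)|\ge|\phi^{(|x|)}(0)|=|\langle e_x,H(\theta)^{|x|}e_0\rangle|\ge\varepsilon^{|x|}.
\]
In the last step, only the shortest paths from $0$ to $x$ contribute, and each has weight $\varepsilon^{|x|}$. \qed

\subsection{Proof of Theorem \ref{counter}}
We flatten the lowest local eigenvalue by changing the potential at a neighboring site. Let $y=(1,0,\dots,0)$. Fix a closed arc around $\frac12+\omega_1$ that avoids $0$ and $\frac12$. We take $v=\cos2\pi\theta+\sum_{j\ge2}h_j$, where the $h_j$ are smooth and supported in this arc, and $\|h_j\|_{C^{1,1-1/j}}\le c2^{-j}$. For small $c$, this $v$ has the stated regularity and critical points.

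Let $u=\cos2\pi\theta+\sum_{i<j}h_i$ be already chosen. Put $L=3j^2$ and $\Lambda=\{x:|x|\le L\}$. We let $\varepsilon\to0$, and constants may depend on $u,\omega,L$. Consider the operator with potential $u$, restricted to $\Lambda$. For $(\theta,E)$ near $(\frac12,-1)$, its resolvent $g$ on $\Lambda\setminus\{0\}$ is given by a Neumann series. The Schur complement $f(\theta,E)$ at the origin is $u(\theta)-E+O(\varepsilon^2)$, and it is smooth in $(\theta,E,\varepsilon)$. By the implicit function theorem there is a point $(\theta_c,E)$, tending to $(\frac12,-1)$, at which $f=\partial_\theta f=0$. We fix this $E$.

Let $\varphi=e_0-\varepsilon g\Delta e_0$. The function $\varphi(y)/\varepsilon$ is smooth in $(\theta,\varepsilon)$ and bounded away from zero. Adding a number $h$ to the potential at $y$ turns $f$ into $f+\varphi(y)^2h/(1+hg(y,y))$. This vanishes for
\[
h(\theta)=-\frac{f}{\varphi(y)^2+f\,g(y,y)} .
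\]
Put $\ell=\varepsilon^{3j}$. For $|\theta-\theta_c|\le2\ell$ and $i=0,1,2$ we have $|\partial_\theta^if|\le C\ell^{2-i}$, and hence $|h^{(i)}|\le C\varepsilon^{-2}\ell^{2-i}$. Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Define
\[
h_j(\theta+\omega_1)=\chi\big((\theta-\theta_c)/\ell\big)h(\theta).
\]
Then $\|h_j\|_{C^{1,1-1/j}}\le C\varepsilon^{-2}\ell^{1/j}=C\varepsilon$, which is as small as we wish.

For $|\theta-\theta_c|\le\ell$, the only site of $\Lambda$ affected by $h_j$ is $y$. So, with the potential $u+h_j$, the restriction to $\Lambda$ has the eigenvalue $E$. Its eigenvector satisfies $\psi(0)=1$ and $|\psi(x)|\le C\varepsilon^{|x|}$. We require the later terms to obey $\sum_{i>j}\|h_i\|_\infty\le\varepsilon^{L+1}$. For the final potential we then have
\[
\|(H(\theta)-E)\psi\|\le C\varepsilon^{L+1},\qquad\|\psi-e_0\|\le C\varepsilon .
\]
With $\eta=\varepsilon^L$, it follows that the spectral measure of $e_0$ gives $(E-\eta,E+\eta)$ mass at least $\frac12$. Integrating over $|\theta-\theta_c|\le\ell$ gives $\cN(E+\eta)-\cN(E-\eta)\ge\ell=\eta^{1/j}$. We take $(\varepsilon_j,E_j,\eta_j)=(\varepsilon,E,\eta)$, with $\varepsilon<1/j$ small enough for all these requirements and those of the earlier steps. \qed

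\appendix
\section{Proof of Lemma \ref{schur}}
For (1), apply $G^P$ to $T_{QQ}(\psi|_Q)=-T_{QP}(\psi|_P)$. All sums converge absolutely because $\beta>0$. This gives $\psi=K^P(\psi|_P)$, and $TK^P=S^P$ gives the second identity. Next differentiate $S^P=(K^P)^*TK^P$. The range of $\partial_EK^P$ lies in $\ell^2(Q)$ and that of $TK^P$ lies in $\ell^2(P)$. Therefore $\partial_ES^P=-(K^P)^*K^P\le-1$.

Part (2) is block Gaussian elimination on $Q\cup U$. Note that $G^{\hat P}_{UU}=(S^P_{UU})^{-1}$.

For (3), we have $\|T\|_{\gamma,2}\le C(v)$. The resolvent identity and $\partial G^P=-G^P(\partial T)G^P$ give $\|G^P\|_{\beta,2}\le C\delta^{-21}$. The other bounds follow from $\|W\|_{\gamma,2}\le\varepsilon_*$ and
\[
K^P=(1-G^PW)1_P,\qquad S^P=(V-E+W-WG^PW)_{PP}.
\]

\section{Proof of Lemma \ref{convex}}
Extend $F$ to $\R$ with $F''=\mu$ outside $I$, so that $\theta_c,\theta_1,\theta_2$ are always defined. If $F(\theta_c)\ge0$, then $F(\theta)\ge\frac\mu2(\theta-\theta_c)^2$. Otherwise $F(\theta)/((\theta-\theta_1)(\theta-\theta_2))$ is a second divided difference of $F$, so it is at least $\mu/2$. This proves the pointwise bound, and letting $\theta\to\theta_i$ gives the bound on $F'(\theta_i)$. Finally, $|F(\theta)|\le t$ forces $\min_i|\theta-\theta_i|\le\sqrt{2t/\mu}$.

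\section{Proof of Lemma \ref{inertia}}
For a covariant family $J$ let $\tau(J)=\int_\T J(\theta)(0,0)\,d\theta$. By covariance, $\tau(J^*J)=\tau(JJ^*)$.

Suppose that $Z^*XZ\le Y$ with $Z$ covariant. Let $\Pi_X,\Pi_Y$ be the negative spectral projections of $X,Y$. For a nonzero $u$ in the range of $\Pi_Y$ we have $\langle Zu,XZu\rangle<0$, so $\Pi_XZu\ne0$. Hence the partial isometry $J$ in the polar decomposition of $\Pi_XZ\Pi_Y$ satisfies $J^*J=\Pi_Y$ and $JJ^*\le\Pi_X$. It is covariant, so $\nu(Y)\le\nu(X)$.

The choice $Z=1$ gives (1), where for the second assertion we compare $X+R$ with $X\pm\sup_\theta\|R\|$. If $Z$ is boundedly invertible, applying the inequality to $Z$ and $Z^{-1}$ gives $\nu(Z^*XZ)=\nu(X)$. Part (2) is the case $Z=\left(\begin{smallmatrix}1&-X_{11}^{-1}X_{12}\\0&1\end{smallmatrix}\right)$.

\begin{thebibliography}{FSW90}
\bibitem[ALSZ]{ALSZ} A. Avila, Y. Last, M. Shamis and Q. Zhou, \emph{On the abominable properties of the almost Mathieu operator with well approximated frequencies}, arXiv:2110.07974.
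\bibitem[AJ10]{AJ10} A. Avila and S. Jitomirskaya, \emph{Almost localization and almost reducibility}, J. Eur. Math. Soc. 12 (2010).
\bibitem[Amo09]{Amo09} S. Hadj Amor, \emph{H\"older continuity of the rotation number for quasi-periodic co-cycles in $SL(2,\R)$}, Comm. Math. Phys. 287 (2009).
\bibitem[Bou00]{Bou00} J. Bourgain, \emph{H\"older regularity of integrated density of states for the almost Mathieu operator in a perturbative regime}, Lett. Math. Phys. 51 (2000).
\bibitem[CD93]{CD93} V. Chulaevsky and E. Dinaburg, \emph{Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum}, Comm. Math. Phys. 153 (1993).
\bibitem[CSZ23]{CSZ23} H. Cao, Y. Shi and Z. Zhang, \emph{Localization and regularity of the integrated density of states for Schr\"odinger operators on $\Z^d$ with $C^2$-cosine like quasi-periodic potential}, arXiv:2303.01071.
\bibitem[CSZ24]{CSZ24} H. Cao, Y. Shi and Z. Zhang, \emph{On the spectrum of quasi-periodic Schr\"odinger operators on $\Z^d$ with $C^2$-cosine type potentials}, arXiv:2310.07407.
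\bibitem[CSZ26]{CSZ26} H. Cao, Y. Shi and Z. Zhang, \emph{Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators}, arXiv:2603.07180.
\bibitem[Din97]{Din97} E. Dinaburg, \emph{Some problems in the spectral theory of discrete operators with quasi-periodic coefficients}, Russian Math. Surveys 52 (1997).
\bibitem[Eli92]{Eli92} L. H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).
\bibitem[FSW90]{FSW90} J. Fr\"ohlich, T. Spencer and P. Wittwer, \emph{Localization for a class of one-dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. 132 (1990).
\bibitem[FV21]{FV21} Y. Forman and T. VandenBoom, \emph{Localization and Cantor spectrum for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth, cosine-like sampling functions}, arXiv:2107.05461.
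\bibitem[GJ24]{GJ24} L. Ge and S. Jitomirskaya, \emph{Intrinsic symplectic structure and sharp arithmetic universality}, preprint, 2024.
\bibitem[GYZ23]{GYZ23} L. Ge, J. You and Q. Zhou, \emph{Exponential dynamical localization: criterion and applications}, arXiv:1901.04258.
\bibitem[Han19]{Han19} R. Han, \emph{Sch'nol's theorem and the spectrum of long range operators}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem[Hay68]{Hay68} E. Haynsworth, \emph{Determination of the inertia of a partitioned Hermitian matrix}, Linear Algebra Appl. 1 (1968).
\bibitem[JK13]{JK13} S. Jitomirskaya and H. Kr\"uger, \emph{Exponential dynamical localization for the almost Mathieu operator}, arXiv:1208.2674.
\bibitem[JS94]{JS94} S. Jitomirskaya and B. Simon, \emph{Operators with singular continuous spectrum. III. Almost periodic Schr\"odinger operators}, Comm. Math. Phys. 165 (1994).
\bibitem[LWYZ]{LWYZ} X. Li, Z. Wang, J. You and Q. Zhou, \emph{Transfer operators, canonical center dynamics, and spectral applications for long-range operators}, arXiv:2606.29154.
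\bibitem[Sin87]{Sin87} Ya. G. Sinai, \emph{Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential}, J. Statist. Phys. 46 (1987).
\bibitem[WXYZ]{WXYZ} J. Wang, X. Xu, J. You and Q. Zhou, \emph{Absolute continuity of the integrated density of states in the localized regime}, arXiv:2305.00457.
\bibitem[XGW]{XGW} J. Xu, L. Ge and Y. Wang, \emph{The precise regularity of the Lyapunov exponent for $C^2$ cos-type quasiperiodic Schr\"odinger cocycles with large couplings}, arXiv:2006.03381.
\bibitem[YY26]{YY26} J. Ye and J. You, \emph{Sharpness of the acceleration-dependent H\"older exponent for the integrated density of states}, arXiv:2611.15014.
\end{thebibliography}
\end{document}
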